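\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\i}{{\mathrm i}}
\def\e{\mathrm e}
\def\ba{\mathbf a}
\def\bb{\mathbf b}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Cantor spectrum of magnetic honeycomb networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a periodic honeycomb network in a magnetic field with irrational flux per cell. The edge lengths, the potentials and the self-adjoint vertex couplings are arbitrary, and the vertices may be replaced by finite graphs. We prove that the spectrum is nowhere dense whenever the Floquet determinant of the cell depends on two independent quasimomenta. No arithmetic condition on the flux or on the lengths is needed. This solves the Ten Martini Problem for the dilated honeycomb with any couplings that detach no edge, and for the kagome lattice with arbitrary nonzero hopping amplitudes. Square networks with fourfold symmetry are covered as well.
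\end{abstract}

\maketitle

\section{Introduction}

Periodic quantum graphs are standard models of crystals and of artificial wire networks, see \cite{BK}. A basic question about them is how the geometry and the vertex couplings decide which spectral gaps are open. For a honeycomb with edge lengths $a,b,c$ and a $\delta$ coupling, Exner and Turek \cite{ET15} found that the answer involves the arithmetic of the length ratios. They later showed that a periodic graph can have a finite nonzero number of gaps \cite{ET17}.

A magnetic field brings in another number, the flux per cell. It has been expected since the work of Azbel and Hofstadter \cite{Az,Ho} that an irrational flux destroys all the bands of a two-dimensional lattice. For the almost Mathieu operator this is the Ten Martini Problem, whose solution was completed by Avila and Jitomirskaya \cite{AJ}. Its stronger form, which asks that every admissible gap be open, is treated in \cite{AYZ,BF}, and for the extended Harper model in the non-self-dual Diophantine regime in \cite{Ha}. Ge, Jitomirskaya and You \cite{GJY1,GJY2,GJY3} have obtained Cantor spectrum at all irrational frequencies for large classes of one-frequency Schr\"odinger operators.

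Less is known about networks. Cantor spectrum was proved for the square lattice with $\delta$ coupling by Br\"uning, Geyler and Pankrashkin \cite{BGP}, and for the equilateral honeycomb by Becker, Han and Jitomirskaya \cite{BHJ}. In both cases the spectrum is, apart from eigenvalues, a preimage of the spectrum of one fixed difference operator. This is no longer true after a dilation. The coefficients of the difference operator then move with the energy, and a curve may well stay inside a moving Cantor set. Other models, such as the kagome lattice \cite{HKR} and lattices with circulant couplings \cite{EP}, have also been studied in a magnetic field, but we know of no general result on their spectra at irrational flux.

Let us describe the operators to be considered. The \emph{cell} $\Gamma_0$ is a finite metric graph with four loose ends, the \emph{ports} $\mathsf L,\mathsf R,\mathsf D,\mathsf U$. It carries a magnetic Schr\"odinger operator with bounded real potentials and with an arbitrary self-adjoint coupling at each of the remaining vertices. We take copies of $\Gamma_0$ indexed by $(n,l)\in\Z^2$. The port $\mathsf R$ of the copy $(n,l)$ is glued to the port $\mathsf L$ of $(n+1,l)$, and its port $\mathsf U$ to the port $\mathsf D$ of $(n,l+1)$. The wave function and its covariant derivative are continuous across the first junction, and are multiplied by $q^n$ across the second one, where
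$$
q=\e^{2\pi\i\omega}.
$$
This defines a self-adjoint operator $H$ which is bounded from below. A homogeneous field with flux $2\pi\omega$ per cell takes this form after a gauge transformation. We also admit \emph{discrete} cells. In that case $\Gamma_0$ is a finite set of sites, four of which are ports, it carries a Hermitian matrix $h$, and $H$ is the sum of the copies of $h$ after the same identification of ports.

We speak of a \emph{honeycomb network} if $\mathsf L,\mathsf D$ are separated from $\mathsf R,\mathsf U$ by a single point of $\Gamma_0$, which is an inner point of an edge, a vertex with $\delta$ coupling, or a site other than a port. Thus we have a hexagonal lattice whose two kinds of vertices are replaced by arbitrary three-terminal devices. The class contains the graph of \cite{ET15}, the rectangular lattice with $\delta$ coupling, and the kagome and Lieb lattices.

Our aim is to prove that such a network has a nowhere dense spectrum at \emph{every} irrational $\omega$, provided its dispersion is two-dimensional. The precise statement is Theorem~\ref{main}. The proof starts from two known ideas. By Kotani theory \cite{Ko}, a band would make the reflection coefficients analytic, as in \cite{AJ}. At resonant energies one then gets two solutions of a dual equation, which Puig's argument \cite{Pu}, made independent of the arithmetic in \cite{GJY1}, is designed to exclude. For networks that exclusion can fail, because the dual equation may be singular on a whole interval of energies. This happens already in the case $b=c$ of \cite{ET15}. The main new step is to show that a band would force the position of the singularity to be an affine function of the rotation number. One slope is then ruled out by a parity argument, and all the others by analytic continuation to an energy outside the spectrum.

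In Sec.~\ref{s: cond} we derive the spectral condition and state the theorem. Eigenvalues are dealt with in Sec.~\ref{s: point} and bands in Sec.~\ref{s: bands}. Sec.~\ref{s: ex} applies the result to particular lattices, and the last section lists some remaining questions.

\section{The spectral condition}\label{s: cond}

\subsection{The scattering matrix of the cell}

Let $\psi$ solve the eigenvalue equation in $\Gamma_0$ at an energy $z\in\C$, with no condition at the ports, and let $\partial\psi$ be its outward covariant derivative at a port. For a discrete cell we require $h\psi=z\psi$ away from the ports, put $\partial\psi=h\psi-\frac z2\psi$ at the ports, and give the ports the weight $\frac12$ in $\|\psi\|^2$. The incoming and outgoing amplitudes, $\ba=\psi+\i\partial\psi$ and $\bb=\psi-\i\partial\psi$, are vectors in $\C^4$. Green's formula gives
\begin{equation}\label{green}
|\ba|^2-|\bb|^2=4\im z\,\|\psi\|^2 .
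\end{equation}
We define the scattering matrix by
$$
S(z):\ (\ba_{\mathsf L},\ba_{\mathsf R},\ba_{\mathsf D},\ba_{\mathsf U})\mapsto(\bb_{\mathsf R},\bb_{\mathsf L},\bb_{\mathsf U},\bb_{\mathsf D}).
$$
The gluing conditions read $\ba=Z\bb$, where $Z=Z_\omega=\diag(X,X^*,Y,Y^*)$ acts on $\ell^2(\Z^2;\C^4)$ and
$$
(X\phi)(n,l)=\phi(n-1,l),\qquad (Y\phi)(n,l)=q^n\phi(n,l-1).
$$
We write $\C_+$ for the open upper half-plane and put
$$
\Sigma=\{E\in\R:\ 1-S(E)Z\ \text{is not invertible}\}.
$$

\begin{lemma}\label{l: S}
The function $S$ is meromorphic in $\C$ and unitary on $\R$. On bounded subsets of $\C_+$ it satisfies
\begin{equation}\label{harnack}
\varrho(z):=1-\|S(z)\|^2\ge c\im z,\qquad c>0.
\end{equation}
There is a discrete set $\mathcal D_0\subset\R$ such that $\sigma(H)\setminus\mathcal D_0=\Sigma\setminus\mathcal D_0$. In particular, $\Sigma\ne\R$.
\end{lemma}

\begin{proof}
To find $\psi$ from $\ba$ one solves a square linear system with entire coefficients. By \eqref{green} it is uniquely solvable in $\C_+$, and $\|S\|<1$ there. Hence $S$ is meromorphic and has no real poles, and \eqref{green} shows that it is unitary on $\R$. The bound \eqref{harnack} is Harnack's inequality in $\C_+$ for the positive harmonic functions $1-\operatorname{Re}\langle v,S(z)u\rangle$, $|u|=|v|=1$.

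Let $\mathcal D_0$ be the set of real zeros of the determinant of the system. For $E\notin\mathcal D_0$ the cell problem with a source $\phi$ and prescribed $\ba$ has a unique solution, and $\bb=S(E)\ba+C\phi$. The bounded map $C$ is onto $\C^4$, because $\psi$ and $\partial\psi$ can take any values at the ports once a source is allowed. (In the discrete case the source at a port is included in the definition of $\partial\psi$.) The equation $(H-E)\psi=\phi$ thus becomes $(1-S(E)Z)\bb=C\phi$, so $H-E$ is bijective exactly when $1-S(E)Z$ is. The last claim follows because $H$ is bounded from below.
\end{proof}

The hypotheses of the theorem concern the polynomial
$$
F(z;x,y)=\det\big(1-S(z)\diag(x,x^{-1},y,y^{-1})\big)=\sum_{|i|,|j|\le1}F_{ij}(z)\,x^iy^j .
$$
Up to a factor depending on $z$ only, this is the usual Floquet determinant of the network with $\omega=0$, since both come from the same linear system by elimination of unknowns. Unitarity gives
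\begin{equation}\label{Fsym}
F_{-i,-j}(E)=\det S(E)\,\overline{F_{ij}(E)},\qquad E\in\R .
\end{equation}

\begin{observation}\label{o: honey}
Every honeycomb network has $F_{11}\equiv0$.
\end{observation}

\begin{proof}
The coefficient $F_{11}$ is the determinant of the block of $S$ which maps $(\ba_{\mathsf L},\ba_{\mathsf D})$ to $(\bb_{\mathsf R},\bb_{\mathsf U})$. Let $z\in\C_+$ and $\ba_{\mathsf R}=\ba_{\mathsf U}=0$. Choose $(\ba_{\mathsf L},\ba_{\mathsf D})\ne0$ so that $\psi$ vanishes at the separating point. Formula \eqref{green} for the part of the cell containing $\mathsf R,\mathsf U$ then gives $\bb_{\mathsf R}=\bb_{\mathsf U}=0$.
\end{proof}

We shall assume one of the following two conditions.
\begin{itemize}
\item Condition C1: $F_{11}\equiv0$, and at least two of the functions $F_{10}$, $F_{01}$, $F_{1,-1}$ are not identically zero.
\item Condition C2: $F_{00}F_{11}\not\equiv F_{10}^2$, and
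$$
F=F_{00}+F_{10}(x+x^{-1}+y+y^{-1})+F_{11}(x+x^{-1})(y+y^{-1}).
$$
\end{itemize}
For a honeycomb network, C1 says only that $F$ is not a function of a single one of the variables $x$, $y$, $x/y$. For a cell with fourfold rotational symmetry, C2 says only that $F$ is not a product of a function of $x$ and a function of $y$. Some such assumption is needed, as a network of disconnected chains has bands at every flux.

\begin{theorem}\label{main}
Assume C1 or C2. Then $\sigma(H)$ is nowhere dense for every irrational $\omega$. All its isolated points belong to a discrete set $\mathcal D$ which depends on the cell only.
\end{theorem}

\noindent The two claims will be proved in Secs.~\ref{s: bands} and \ref{s: point}, respectively. The hypotheses of the theorem are assumed in both sections.

\subsection{Reduction to a chain}

The Fourier transformation in $l$ decomposes $1-SZ$ into block tridiagonal operators on $\ell^2(\Z;\C^4)$. These \emph{fibres} depend norm continuously on $\theta\in\T=\R/\Z$, and $Y$ acts in them as multiplication by $\e^{2\pi\i(\theta+n\omega)}$. We identify $\theta$ with $y=\e^{2\pi\i\theta}$ and write $f^\omega(\theta)=f(\theta+\omega)$. Integrals are taken over $\theta\in\T$.

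Split $S$ into $2\times2$ blocks $S_{jk}$, put $\mathcal Y=\diag(y,y^{-1})$, and define
$$
d=\det(1-S_{22}\mathcal Y),\qquad
s=\begin{pmatrix}t&r'\\ r&t'\end{pmatrix}=S_{11}+S_{12}\mathcal Y(1-S_{22}\mathcal Y)^{-1}S_{21}.
$$
Where $d\ne0$, the vertical amplitudes can be eliminated. The amplitudes $u_n=\ba_{\mathsf L}(n)$ and $v_n=\bb_{\mathsf L}(n)$ then obey
\begin{equation}\label{chain}
(u_{n+1},v_n)=s(\theta+n\omega)\,(u_n,v_{n+1}).
\end{equation}
Let $|y|=1$. The incoming and outgoing vertical amplitudes have equal norms. Hence $\|s\|\le\|S\|$ if $S$ is a contraction, and $s$ is unitary if $S$ is. We put
$$
\tau=d\,t,\qquad \tau'=d\,t',\qquad A=d\begin{pmatrix}\det s&r'\\-r&1\end{pmatrix}.
$$
It follows from \eqref{chain} that $\Psi_n=(u_n,v_n)$ satisfies $\tau'\Psi_{n+1}=A\Psi_n$, with the coefficients taken at $\theta+n\omega$. Schur's formula gives
\begin{equation}\label{AF}
\det A=\tau\tau',\qquad F=\tr A-\tau x-\tau'x^{-1}.
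\end{equation}
The functions $d$, $d\det s$ and the entries of $ds$ are minors of
$$
\begin{pmatrix}S_{11}&-S_{12}\mathcal Y\\S_{21}&1-S_{22}\mathcal Y\end{pmatrix}.
$$
They are therefore \emph{of degree one}, by which we mean linear combinations of $y^{-1},1,y$, and their coefficients are polynomials in the entries of $S$.

For unitary $S$ and $|y|=1$ we have $|\tau|=|\tau'|$. Where this number is nonzero, the transfer matrix $T=A/\tau'$ preserves the form $|u|^2-|v|^2$.

\begin{observation}\label{o: d}
Let $S$ be unitary, $|y_0|=1$ and $d(y_0)=0$. Then $A,\tau,\tau'$ vanish at $y_0$, and $1-SZ$ is not invertible.
\end{observation}

\begin{proof}
For the matrix $\rho S$ with $0<\rho<1$, the entries of $A$ and the numbers $\tau,\tau'$ are bounded by $|d|$. Letting $\rho\to1$ gives the first claim. If $S_{22}\mathcal Yv=v\ne0$, then $S_{12}\mathcal Yv=0$ by unitarity. The fibre at $y_0$ thus has a null vector supported at $n=0$.
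\end{proof}

\section{Point spectrum}\label{s: point}

By \eqref{AF}, each of the conditions C1, C2 implies that $\tau$ is not the zero function of $(y,z)$. Hence the set
$$
\mathcal D=\mathcal D_0\cup\{E\in\R:\ \tau(\cdot,E)\equiv0\}
$$
is discrete.

\begin{proposition}\label{p: point}
All eigenvalues of $H$, and hence all isolated points of $\sigma(H)$, belong to $\mathcal D$.
\end{proposition}

\begin{proof}
We use the standard argument for ergodic operators. Let $E\notin\mathcal D$. For almost every $\theta$ the function $\tau$, and therefore also $d$, has no zero on the orbit $\theta+\omega\Z$. The projection $P_\theta$ onto the kernel of the fibre then has rank at most two. By covariance, $\int\tr(P_\theta)_{nn}\,\d\theta$ does not depend on $n$. Its sum over $n$ is finite, so $P_\theta=0$ almost everywhere.
\end{proof}

\section{Absence of bands}\label{s: bands}

In view of Lemma~\ref{l: S} it remains to show that $\Sigma$ contains no interval.

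\subsection{The Lyapunov exponent}

For an analytic matrix function $A$ on $\T$ and $\omega\in\R$ put
$$
L(\omega,A)=\lim_{n\to\infty}\frac1n\int\log\|A(\theta+(n-1)\omega)\cdots A(\theta)\|\,\d\theta\in[-\infty,\infty).
$$
We need the following theorem of Avila, Jitomirskaya and Sadel \cite[Thm.~1.5]{AJS}: \emph{$L$ is jointly continuous in $\omega$ and in the analytic function $A$ at every point with irrational $\omega$. The matrices $A(\theta)$ need not be invertible.}

We write $L(z)=L(\omega,A(\cdot,z))$. Let $M(P)=\exp\int\log|P|\,\d\theta$ be the Mahler measure of a Laurent polynomial. It is continuous in the coefficients as long as the degree is bounded. Put
$$
\mu_1=M\Big(\sum_jF_{1j}y^j\Big)=M(\tau),\qquad \mu_2=M\Big(\sum_iF_{i1}x^i\Big).
$$
The next lemma adapts to networks the use of Chambers' relation \cite{Ch} together with the continuity of $L$, cf.~\cite{BJ}.

\begin{lemma}\label{l: LE}
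If $E\in\Sigma$, then $L(E)\le\log\max\{\mu_1(E),\mu_2(E)\}$.
\end{lemma}

\begin{proof}
Let $p/N$ run through the convergents of $\omega$. Since $Z_{p/N}\to Z_\omega$ strongly, there are unimodular numbers $c_N\to1$ such that $1\in\sigma(c_NS(E)Z_{p/N})$. In this proof $A$, $d$, $\tau$ and $\mu=\max\{\mu_1,\mu_2\}$ refer to the unitary matrix $c_NS(E)$. Put $A_n=A(\theta+np/N)$ and $B(\theta)=A_{N-1}\cdots A_0$. Factorizing $\tau$ we get
$$
|\det B(\theta)|^{1/2}=\prod_{n=0}^{N-1}|\tau(\theta+np/N)|\le4\mu^N .
$$

The periodic operator $1-c_NS(E)Z_{p/N}$ has a nonzero Bloch solution in some fibre $\theta_0$. We claim that $|\tr B(\theta_0)|\le8\mu^N$. If $d$ has a zero on the orbit of $\theta_0$, then $B(\theta_0)=0$ by Observation~\ref{o: d}. Otherwise the vectors $\Psi_n$ of the Bloch solution are not all zero. If $\tau$ has no zero on the orbit, both eigenvalues of $B(\theta_0)$ have modulus $|\det B(\theta_0)|^{1/2}$. In the remaining case, choose consecutive zeros $j<j'$ of $\tau$ along the orbit with $\Psi_{j+1}\ne0$. This vector spans the range of $A_j$, and $A_{j'}\Psi_{j'}=0$. Hence $A_{j'}\cdots A_j=0$ and $B(\theta_0)$ is nilpotent. The claim follows.

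Write $A=A^-y^{-1}+A^0+A^+y$. By \eqref{AF}, the characteristic polynomial of $A^+$ is $\lambda^2-F_{01}\lambda+F_{11}F_{-1,1}$. If $F_{11}\neq0$, its roots are the zeros of $F_{11}x^2+F_{01}x+F_{-1,1}$ multiplied by $-F_{11}$. If $F_{11}=0$, they are $0$ and $F_{01}$. In either case their moduli do not exceed $\mu_2$, and by \eqref{Fsym} the same is true for $A^-$. Since $\tr B$ has period $1/N$,
$$
\tr B=b_-y^{-N}+b_0+b_+y^N,\qquad |b_\pm|=|\tr(A^\pm)^N|\le2\mu^N .
$$
Consequently $|\tr B|\le16\mu^N$ on $\T$, and the spectral radius of $B$ is at most $20\mu^N$. Thus $L(p/N,A)\le\log\mu+N^{-1}\log20$. The continuity theorem allows us to let $N\to\infty$.
\end{proof}

\subsection{Reflection coefficients}

For $z\in\C_+$ consider the maps
$$
\Phi(\theta,z)\zeta=r+\frac{tt'\zeta}{1-r'\zeta},\qquad
\Phi'(\theta,z)\zeta=r'+\frac{tt'\zeta}{1-r\zeta}.
$$
With $\nu=t/(1-r'\zeta)$ we have $s(1,\nu\zeta)=(\nu,\Phi\zeta)$. Hence $|\zeta|\le1$ implies $|\Phi\zeta|\le\|s\|<1$, and likewise for $\Phi'$. Both maps are thus uniform contractions in the hyperbolic metric of the unit disc. Iterating them, we obtain unique continuous solutions of
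$$
f=\Phi f^\omega,\qquad g^\omega=\Phi'g,\qquad |f|,|g|<1 .
$$
These are the reflection coefficients of the right and the left half of the chain. They are holomorphic in $z$. For $z$ in a compact subset of $\C_+$ the inequality $\|s\|<1$ persists in a complex strip around $\T$, so $f$ and $g$ are also holomorphic in $\theta$ and bounded by one in that strip. We have
\begin{equation}\label{diag}
T\binom1f=\nu_+\binom1{f^\omega},\qquad T\binom g1=\nu_-\binom{g^\omega}1,
\end{equation}
where
$$
\nu_+=\frac t{1-r'f^\omega},\qquad \nu_-=\frac{1-rg}{t'} .
$$
The functions
$$
\ell_+=\int\log|d\,(1-r'f^\omega)|\,\d\theta,\qquad \ell_-=\int\log|d\,(1-rg)|\,\d\theta
$$
are harmonic in $\C_+$. They determine the decay rates
\begin{equation}\label{gamma}
\begin{split}
\gamma_+&=-\int\log|\nu_+|\,\d\theta=\ell_+-\log M(\tau),\\
\gamma_-&=\int\log|\nu_-|\,\d\theta=\ell_--\log M(\tau').
\end{split}
\end{equation}

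\begin{lemma}\label{l: gamma}
{\rm(i)} In $\C_+$ we have $\ell_-\le L$, $\gamma_+>0$ and
$$
\gamma_-\ge\frac\varrho2\int\frac{\d\theta}{1-|g|^2}.
$$
{\rm(ii)} If $E_0\in\R\setminus\Sigma$, then $\gamma_+(z)$ is bounded away from zero for $z\in\C_+$ close to $E_0$.
\end{lemma}

\begin{proof}
(i) The first inequality follows from $A\binom g1=d\,(1-rg)\binom{g^\omega}1$. Applying $s$ to the vectors $(1,\nu_+f^\omega)$ and $(g/\nu_-,1)$, we get
\begin{equation}\label{flux}
\begin{split}
|\nu_+|^2(1-|f^\omega|^2)&\le1-|f|^2-\varrho,\\
|\nu_-|^{-2}(1-|g|^2)&\le1-|g^\omega|^2-\varrho .
\end{split}
\end{equation}
It remains to take logarithms, integrate, and use $-\log(1-x)\ge x$.

(ii) For $z$ near $E_0$ the fibres have uniformly bounded inverses. As the fibres are block tridiagonal, the entries of the inverses are $O(\e^{-c|n-n'|})$ with a fixed $c>0$, by the Combes--Thomas estimate. For $z\in\C_+$ put
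$$
u_n=\prod_{j=0}^{n-1}\nu_+(\theta+j\omega),\qquad v_n=f(\theta+n\omega)u_n\qquad(n\ge0).
$$
Add the corresponding vertical amplitudes and extend by zero to $n<0$. This sequence is square summable by \eqref{flux}, and the fibre maps it to a finitely supported one. Hence $u_n=O(\e^{-cn})$, and the ergodic theorem gives $\gamma_+\ge c$.
\end{proof}

\emph{From now on we suppose that $\Sigma$ contains an open interval $I$.} We shall repeatedly replace $I$ by a relatively compact subinterval.

The gauge transformation $q^{nl}$, followed by the exchange of $n$ and $l$, interchanges $X$ with $Y$ and changes the sign of $\omega$. Conditions C1 and C2 are symmetric in $x$ and $y$. One of the closed sets $\{\mu_1\ge\mu_2\}$, $\{\mu_1\le\mu_2\}$ has an interior point in $I$, so we may assume that $\mu_1\ge\mu_2$ on $I$.

We may further assume the following. Each $F_{ij}$ is identically zero or has no zero near $I$. The zeros of $\tau$ and $\tau'$ in the variable $y$ are holomorphic functions of $z$ near $I$. Each of them is unimodular either everywhere or nowhere on $I$. By Jensen's formula, $\log M(\tau')$ is then Lipschitz near $I$ and real analytic on $I$, where it equals $\log\mu_1$.

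\begin{proposition}\label{p: kotani}
The functions $f,g$ extend holomorphically to a complex neighbourhood of $\T\times I$. On $\T\times I$ they satisfy $f=\bar g$ and $|f|<1$.
\end{proposition}

\begin{proof}
We have $\log M(\tau')\le\ell_-\le L$ in $\C_+$. By Lemma~\ref{l: LE} and the continuity of $L$, the harmonic function $\ell_-$ attains the real analytic boundary values $\log\mu_1$ on $I$. It therefore extends harmonically across $I$, and $\gamma_-(z)=O(\im z)$ locally near $I$. By \eqref{harnack} and Lemma~\ref{l: gamma}(i), the integral $\int(1-|g|^2)^{-1}\d\theta$ is locally bounded there. Fatou's lemma shows that the boundary values satisfy $|g|<1$ almost everywhere on $\T\times I$.

To identify $f$ we follow the idea of Breimesser and Pearson \cite{BP}. For almost every $(\theta,E)$ the matrix $T$ preserves $|u|^2-|v|^2$, and $(1,\bar g)$ is orthogonal to $(g,1)$ with respect to this form. Hence $\Phi$ is an automorphism of the disc, and $\bar g=\Phi\bar g^\omega$. Fix $\zeta$ in the disc and put
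$$
f_n(\theta,z)=\Phi(\theta,z)\cdots\Phi(\theta+(n-1)\omega,z)\zeta .
$$
Automorphisms preserve $\rho(\zeta,\zeta')=|\zeta-\zeta'|/|1-\bar\zeta\zeta'|$. Thus, almost everywhere on $\T\times I$,
$$
|f_n(\theta,E)-\bar g(\theta,E)|\le2\rho\big(\zeta,\bar g(\theta+n\omega,E)\big).
$$
The functions $f_n$ are bounded by one, holomorphic in $\C_+$, and converge there to $f$. Their boundary values therefore converge weak-$*$ in $L^\infty(\T\times\R)$. Choose $n\to\infty$ so that $n\omega\to0$ in $\T$ and $g(\theta+n\omega,E)\to g(\theta,E)$ almost everywhere. We obtain $|f-\bar g|\le2\rho(\zeta,\bar g)$ almost everywhere. Letting $\zeta$ run through a countable dense set gives $f=\bar g$ almost everywhere.

Define $f(\theta,z)=\overline{g(\theta,\bar z)}$ for $\im z<0$. By Morera's theorem, the Fourier coefficients $\hat f_j(z)$ are holomorphic and bounded by one in the disc with diameter $I$. On a small closed disc in $\C_+$ they satisfy $|\hat f_j|\le\e^{-c|j|}$. The two-constants theorem gives the same bound, with a smaller $c>0$, on every compact subset. Hence $f$ is jointly holomorphic near $\T\times I$, and so is $g$. The maximum principle in $z$ gives $|f|<1$.
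\end{proof}

\begin{corollary}\label{c: nonsing}
The functions $\tau$, $\tau'$ and $d$ have no zeros on $\T\times I$.
\end{corollary}

\begin{proof}
By Observation~\ref{o: d} it suffices to consider $\tau$. Suppose that it has a zero $y_0(E)$ which is unimodular throughout $I$. If $d(y_0(E),E)\ne0$ for some $E$, then $t=0$ and $|f|=|r|=1$ at that point, contrary to Proposition~\ref{p: kotani}. So $d(y_0(E),E)=0$ on $I$.

Under C2, Observation~\ref{o: d} and \eqref{AF} give $F(E;x,y_0(E))=0$ for all $x$. This implies $F_{00}F_{11}\equiv F_{10}^2$, which is excluded. Under C1, the function $y_0=-F_{1,-1}/F_{10}$ is meromorphic in $\C$. The relations $|y_0|=1$ and $d(y_0(E),E)=0$ therefore extend from $I$ to $\R$. Observation~\ref{o: d} gives $\Sigma=\R$, contrary to Lemma~\ref{l: S}.
\end{proof}

The winding number of $d$ on $\T$ is zero, as one sees by deforming $S$ to $0$ through its multiples. Under C2 the same is true of $\tau$, because $\tau(y)=\tau(1/y)$. Under C1 we have $\tau=-F_{10}-F_{1,-1}y^{-1}$, whose winding number is $0$ or $-1$. In the second case we make the replacement
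\begin{equation}\label{flip}
(t,t',\tau,\tau')\ \to\ (yt,\ y^{-1}t',\ y\tau,\ y^{-1}\tau').
\end{equation}
It multiplies $T$ and $\nu_\pm$ by $y$ and leaves $d,A,f,g,\ell_\pm,\gamma_\pm$ unchanged. The matrix $s$ remains unitary, and $\tau,\tau'$ remain of degree one.

In all cases $\nu_\pm$ now have winding number zero. Thus $\log\nu_\pm$ are holomorphic near $\T\times I$, and we can define
$$
\kappa_\pm(z)=\frac1{2\pi\i}\int\log\nu_\pm\,\d\theta,\qquad \xi=\kappa_+-\kappa_- .
$$
These functions are real on $I$, where \eqref{flux} holds with equalities and $\varrho=0$. For $z\in\C_+$ near $I$ we have
\begin{equation}\label{imxi}
2\pi\im\xi=\gamma_++\gamma_->0 .
\end{equation}
The rotation number $\xi$ is therefore not constant. We may assume that it maps $I$ diffeomorphically onto an open interval $J$.

\subsection{Resonant energies}

For $E\in I$ let $R(x)$ be the coefficient of $y^{-1}$ in
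$$
d\,\det\big(s-\diag(x,x^{-1})\big)=\tr A-\tau x^{-1}-\tau'x .
$$
Given a unimodular $\lambda$, let $D$ be the unitary operator on $L^2(\T;\C^2)$ which multiplies the $j$th Fourier coefficient by $D_j=\diag(\lambda q^j,\lambda^{-1}q^{-j})$. The following lemma takes the place of the simplicity of eigenvalues in Puig's argument.

\begin{lemma}\label{l: mult}
Let $0<\varepsilon\le1$ and let $K$ be a positive integer. Suppose that there is a two-dimensional subspace of $L^2(\T;\C^2)$ whose unit vectors $\phi$ all satisfy
$$
\|(s-D)\phi\|\le\varepsilon,\qquad\sum_{|j|>K}|\hat\phi_j|^2\le\tfrac12 .
$$
Then
$$
\prod_{|j|\le K}|R(\lambda q^j)|\le3\cdot32^{2K+1}\sqrt\varepsilon .
$$
\end{lemma}

\begin{proof}
The polynomial $y\,d(y)$ has exactly one zero $y_1$ in the unit disc. Put $\beta(y)=(y-y_1)/(1-\bar y_1y)$. Then $\beta s$ and $\beta\det s$ are holomorphic in the closed disc, and hence $\det(\beta s)$ vanishes at $y_1$. Let $\Pi$ be the orthogonal projection onto a line in the kernel of $(\beta s)(y_1)$. The matrices
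$$
G=\Pi+\beta(1-\Pi),\qquad G'=sG
$$
are holomorphic in the closed disc and unitary on the circle. Put $W_j=G'(0)-D_jG(0)$ and $R_j=R(\lambda q^j)$. Since $\det G=\beta$, we have $R_j=(yd/\beta)(0)\det W_j$. Now $|d|\le4$ on the circle and $\|W_j\|\le2$. We may assume that $R_j\ne0$ for $|j|\le K$, and we get
\begin{equation}\label{W}
|R_j|\le16,\qquad\|W_j^{-1}\|\le8/|R_j| .
\end{equation}

Let $P$ be the projection onto the frequencies $j\ge-K$. The requirement $(1-\Pi)(y^KP\phi)(y_1)=0$ is one linear condition, so some unit vector $\phi$ of our subspace satisfies it. Then $P\phi=Gw$ with $w=Pw$, and $sP\phi=G'w$ also lies in the range of $P$.

Put $w'=Ps(1-P)\phi$. As $s$ is unitary, the decomposition $Ps\phi=sP\phi+w'$ is orthogonal. As $D$ commutes with $P$, we have $\|Ps\phi\|\le\|P\phi\|+\varepsilon$. It follows that $\|w'\|^2\le3\varepsilon$, and therefore
$$
\|G'w-DGw\|=\|P(s-D)\phi-w'\|\le3\sqrt\varepsilon .
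$$
In terms of Fourier coefficients this is a triangular system. Its diagonal blocks are the $W_j$, and all its blocks have norm at most two. Let $m_j=3\sqrt\varepsilon+2\sum_{i\le j}|\hat w_i|$. By \eqref{W},
$$
|\hat w_j|\le\frac{8\,m_{j-1}}{|R_j|},\qquad m_j\le\frac{32\,m_{j-1}}{|R_j|},\qquad m_{-K-1}=3\sqrt\varepsilon .
$$
The coefficients $\hat\phi_j$ with $|j|\le K$ coincide with those of $G\sum_{i\le K}\hat w_iy^i$. Hence $\sum_{i\le K}|\hat w_i|^2\ge\frac12$, so that $m_K\ge1$. This gives the claim.
\end{proof}

In what follows $N$ runs through the denominators of the convergents of $\omega$, and
$$
\Lambda=\Z+\omega\Z,\qquad\Lambda_m=\{l+j\omega:\ l,j\in\Z,\ |j|\le m\}.
$$
By the best approximation property of the convergents,
\begin{equation}\label{sep}
|x|\ge\frac1{2N}\qquad\text{for all nonzero } x\in\Lambda_{N-1}.
\end{equation}
After shrinking $I$, we fix $\delta>0$ such that $f$, $g$ and $\log\nu_\pm$ are holomorphic and bounded in the annulus $|\log|y||\le2\delta$, uniformly in $E\in I$. The truncation used in the next proof follows the all-frequency argument of \cite{GJY1}.

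\begin{proposition}\label{p: res}
Let $0<\eta<\frac1{10}$ and $K=\lceil\eta N\rceil$. If $N$ is large enough, then every $E\in I$ with $\xi(E)\in\Lambda_{K/2}$ satisfies
\begin{equation}\label{prod}
\prod_{|j|\le K}\big|R\big(\e^{2\pi\i(\kappa_+(E)+j\omega)}\big)\big|\le3\cdot32^{2K+1}\e^{-\delta N/2}.
\end{equation}
\end{proposition}

\begin{proof}
All the estimates below are uniform in $E$. The Fourier coefficients $c_j^\pm$ of $\log\nu_\pm$ are $O(\e^{-2\delta|j|})$. Put
$$
\varphi_\pm=\sum_{0<|j|<N}\frac{c_j^\pm\,y^j}{q^j-1}.
$$
By \eqref{sep} and dominated convergence, $\varphi_\pm=o(N)$ for $|\log|y||\le\delta$. On $\T$ we have
$$
\log\nu_\pm=2\pi\i\kappa_\pm+\varphi_\pm^\omega-\varphi_\pm+O(\e^{-2\delta N}).
$$
Let $\xi(E)\equiv n\omega\pmod1$ with $|n|\le K/2$, and put
$$
\lambda=\e^{2\pi\i\kappa_+},\qquad\Psi_+=\e^{\varphi_+}\binom1f,\qquad\Psi_-=y^{-n}\e^{\varphi_-}\binom g1 .
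$$
By \eqref{diag}, $T\Psi_\pm=\lambda(1+O(\e^{-2\delta N}))\Psi_\pm^\omega$, with the same $\lambda$ for both signs. Since $1-fg$ is bounded away from zero on $\T$, the matrix with the columns $\Psi_\pm$ and its inverse are bounded there by $\e^{o(N)}$. Hence every linear combination $\Psi=(u,v)$ of $\Psi_+,\Psi_-$ with unit $L^2$ norm satisfies
$$
\|T\Psi-\lambda\Psi^\omega\|\le\e^{-2\delta N+o(N)},\qquad|\hat\Psi_j|\le\e^{-\delta(|j|-K/2)+o(N)} .
$$
The map $\Psi\mapsto\phi=(u,\lambda v^\omega)$ preserves the norms of all Fourier coefficients, and $D\phi=(\lambda u^\omega,v)$. If $T\Psi=(u',v')$, then $s(u,v')=(u',v)$. Thus $\|(s-D)\phi\|\le2\|T\Psi-\lambda\Psi^\omega\|$. For large $N$, Lemma~\ref{l: mult} applies with $\varepsilon=\e^{-\delta N}$.
\end{proof}

\begin{corollary}\label{c: root}
For no subinterval of $I$ is $|R|$ bounded away from zero on the unit circle.
\end{corollary}

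\begin{proof}
Since $\Lambda$ is dense, every subinterval contains an $E$ with $\xi(E)\in\Lambda$. If $|R|\ge c>0$, the left-hand side of \eqref{prod} is at least $c^{2K+1}$. This is impossible for a small $\eta$ and large $N$.
\end{proof}

Under C2 we have $R(x)=F_{10}+F_{11}(x+x^{-1})=-\tau(x)$. Corollaries~\ref{c: nonsing} and \ref{c: root} then contradict each other, which proves Theorem~\ref{main} in this case.

\subsection{The singular case}

Assume now C1. Then
$$
R(x)=F_{0,-1}+F_{1,-1}\,x^{-1}\qquad\text{or}\qquad R(x)=F_{0,-1}+F_{-1,0}\,x ,
$$
the second formula being valid if the replacement \eqref{flip} was made. By C1 and \eqref{Fsym}, the two coefficients are not both identically zero. By Corollary~\ref{c: root} they have the same modulus on $I$. Thus $R$ has a single zero $x_*(z)$, which is meromorphic in $\C$ and unimodular on $I$, and $|R(x)|\ge c|x-x_*|$ on the circle.

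Write $x_*=\e^{2\pi\i\vartheta}$ with $\vartheta$ real analytic on $I$. We regard
$$
\chi=\vartheta-\kappa_+
$$
as a real analytic function of the variable $\xi\in J$.

\begin{lemma}\label{l: close}
There is an $\eta\in(0,\frac1{10})$ such that, with $K=\lceil\eta N\rceil$ and all $N$ large enough,
$$
\dist(\chi(\xi),\Lambda_K)\le\e^{-\delta N/4}\qquad\text{for all }\xi\in J\cap\Lambda_{K/2}.
$$
\end{lemma}

\begin{proof}
Order the numbers $\dist(\chi(\xi)-j\omega,\Z)$, $|j|\le K$, as $e_0\le e_1\le\dots\le e_{2K}$. By \eqref{sep} we have $e_i\ge i/(4N)$, and hence
$$
\prod_{i=1}^{2K}e_i\ge\frac{(2K)!}{(4N)^{2K}}\ge\Big(\frac\eta6\Big)^{2K}.
$$
Now \eqref{prod} gives $e_0\le C(C/\eta)^{2K}\e^{-\delta N/2}$, with $C$ independent of $\eta$ and $N$. Since $\eta\log(C/\eta)\to0$ as $\eta\to0$, the claim follows.
\end{proof}

\begin{lemma}\label{l: affine}
The function $\chi$ is affine, and its slope is different from $-\frac12$.
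\end{lemma}

\begin{proof}
Fix $\xi_0\in J\cap\Lambda$. By Dirichlet's theorem and \eqref{sep}, for large $N$ there is an $h\in\Lambda_{K/4}$ with $\frac1{2N}\le h\le\frac8K$. The points $\xi_0$ and $\xi_0\pm h$ then belong to $J\cap\Lambda_{K/2}$. By Lemma~\ref{l: close}, the number
$$
\chi(\xi_0+h)-2\chi(\xi_0)+\chi(\xi_0-h)=\big(\chi''(\xi_0)+o(1)\big)h^2
$$
lies within $4\e^{-\delta N/4}$ of an element of $\Lambda_{4K}$. It is also $O(N^{-2})$, so this element is zero by \eqref{sep}. Since $h^2\ge\frac1{4N^2}$, we get $\chi''(\xi_0)=0$. Such points $\xi_0$ are dense, and hence $\chi$ is affine.

Suppose that the slope is $-\frac12$. Choose $\xi_0,\xi_1\in J\cap\Lambda$ with $\xi_1-\xi_0\notin2\Lambda$. For large $N$ the number $\xi_1-\xi_0=2\chi(\xi_0)-2\chi(\xi_1)$ lies within $4\e^{-\delta N/4}$ of an element of $2\Lambda_{2K}$. The difference of the two is a nonzero element of $\Lambda_{5K}$, which contradicts \eqref{sep}.
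\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
By Lemma~\ref{l: affine} there is a real $m\ne0$ such that
\begin{equation}\label{lin}
2\vartheta-\kappa_+-\kappa_-=2\chi+\xi=m\xi+\mathrm{const}\qquad\text{on }I.
\end{equation}
Let $\tau_0,\tau_0'$ be the constant terms of the Laurent polynomials $\tau,\tau'$. They are meromorphic in $\C$. Each of $\tau,\tau'$ has at most one other term, and near $I$ the constant term dominates, because the winding number is zero. Taking determinants in \eqref{diag}, we find
$$
\nu_+\nu_-(1-f^\omega g^\omega)=\frac\tau{\tau'}\,(1-fg),\qquad\text{hence}\qquad\e^{2\pi\i(\kappa_++\kappa_-)}=\frac{\tau_0}{\tau_0'} .
$$
The function $\Theta=x_*^2\,\tau_0'/\tau_0$ is meromorphic in $\C$. By \eqref{lin} it is a unimodular constant times $\e^{2\pi\i m\xi}$ near $I$. In particular $|\Theta|=1$ on $I$, and therefore on all of $\R$. By \eqref{gamma} and \eqref{imxi},
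$$
\ell_++\ell_--\log|\tau_0\tau_0'|=-\frac1m\log|\Theta|
$$
for $z\in\C_+$ near $I$. Both sides are harmonic in $\C_+$ outside a discrete set, so the identity holds there as well. For every $z$ we have $M(\tau)\ge|\tau_0|$ and $M(\tau')\ge|\tau_0'|$. Consequently
$$
0<\gamma_+\le\gamma_++\gamma_-\le-\frac1m\log|\Theta|
$$
in $\C_+$ outside that set. The right-hand side tends to zero as $z$ approaches any real point. By Lemma~\ref{l: gamma}(ii) this means $\Sigma=\R$, contrary to Lemma~\ref{l: S}.

Hence $\Sigma$ contains no interval, and neither does $\sigma(H)$. Together with Proposition~\ref{p: point} this proves the theorem.
\end{proof}

\section{Particular lattices}\label{s: ex}

\subsection{The dilated honeycomb}

Consider the magnetic Laplacian on the hexagonal lattice with edge lengths $(l_1,l_2,l_3)=(a,b,c)$. The self-adjoint couplings at its two kinds of vertices are described by scattering matrices $Q(k)$ and $Q'(k)$, where $z=k^2$. These are rational in $k$. For real $k$ they are unitary and satisfy $Q(k)^*=Q(-k)$ and $Q'(k)^*=Q'(-k)$, see \cite[Chap.~2]{BK}. We say that a coupling \emph{detaches} an edge if the corresponding row and column of its scattering matrix vanish identically off the diagonal.

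\begin{corollary}\label{c: honey}
If neither coupling detaches an edge, then the spectrum is nowhere dense for all $a,b,c>0$ and all irrational $\omega$. This applies in particular to the $\delta$ coupling of any strength $\alpha\in\R$.
\end{corollary}

\begin{proof}
If $Q_{12}\equiv0$, then $Q_{21}\equiv0$. The orthogonality of the first two columns then gives $Q_{31}\equiv0$ or $Q_{32}\equiv0$, so an edge is detached. Thus no off-diagonal entry of $Q$ or $Q'$ vanishes identically. The Floquet determinant is
$$
\det\big(1-Q\,\e^{\i k\mathcal L}\mathcal X\,Q'\e^{\i k\mathcal L}\mathcal X^{-1}\big),\qquad\mathcal L=\diag(a,b,c),\quad\mathcal X=\diag(1,x,y).
$$
For $\{i,j,n\}=\{1,2,3\}$, its coefficient at $\mathcal X_j/\mathcal X_i$ has the form
$$
\e^{\i k(l_i+l_j)}\big(-Q_{ij}Q'_{ji}+\e^{2\i kl_n}\rho_{ij}(k)\big)
$$
with a rational function $\rho_{ij}$. It is not identically zero, so C1 holds.
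\end{proof}

For the $\delta$ coupling the three coefficients are proportional to $\sin ak$, $\sin bk$ and $\sin ck$, as computed in \cite{ET15}. The singular case of Sec.~\ref{s: bands} is met when $b=c$ and $|\sin bk|<|\sin ak|$.

\subsection{The kagome and Lieb lattices}

For the kagome lattice we take as the cell two triangles with one common site. The other two sites of one triangle are $\mathsf L,\mathsf D$, and those of the other are $\mathsf R,\mathsf U$.

\begin{corollary}
Consider the kagome lattice with arbitrary real potentials on its three sublattices and arbitrary nonzero complex amplitudes on the six bonds of the cell. At every irrational flux per cell its spectrum is nowhere dense.
\end{corollary}

\begin{proof}
Let $h_{ij}$ and $h'_{ij}$ be the amplitudes in the two triangles. The off-diagonal entries of the $3\times3$ Bloch matrix are $h_{ij}+h'_{ij}\mathcal X_j/\mathcal X_i$. In its characteristic polynomial the coefficient at $\mathcal X_j/\mathcal X_i$ is $\pm z\,h_{ji}h'_{ij}+\mathrm{const}$. Hence C1 holds.
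\end{proof}

The phases of the amplitudes allow any distribution of the flux among the two triangles and the hexagon.

The Lieb lattice has a central site joined to the four ports. Take the amplitude $1$ on the horizontal bonds and $\sqrt\lambda$ on the vertical ones, where $\lambda>0$. Then C1 holds, and $H^2$ acts on the central sites as
$$
2+2\lambda+X+X^*+\lambda(Y+Y^*).
$$
Theorem~\ref{main} therefore contains the Ten Martini theorem of \cite{AJ} as a special case.

\subsection{The square lattice}

\begin{corollary}
Consider the magnetic Laplacian on the equilateral square lattice with a self-adjoint vertex coupling which is circulant, that is, invariant under rotation by a right angle. Unless the horizontal lines are decoupled from the vertical ones, the spectrum is nowhere dense at every irrational flux.
\end{corollary}

\begin{proof}
By symmetry $F$ has the form required in C2. Let $a$ be the edge length, and let $Q_0$, $Q_+$, $Q_-$ be the amplitudes for going straight, turning left and turning right. Up to a common factor, the $F_{ij}$ are polynomials in $\e^{\i ka}$ with coefficients rational in $k$. They begin with
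$$
F_{00}=1+\dots,\qquad F_{10}=-Q_0\e^{\i ka}+\dots,\qquad F_{11}=(Q_0^2-Q_+Q_-)\e^{2\i ka}.
$$
Thus $F_{00}F_{11}\equiv F_{10}^2$ would imply $Q_+Q_-\equiv0$. Since $\overline{Q_+(k)}=Q_-(-k)$ for real $k$, both turning amplitudes would then vanish.
\end{proof}

\section{Summary and open questions}

We have shown that an irrational flux leaves no band in the spectrum of a honeycomb network with two-dimensional dispersion. Without the field, the existence of gaps depends on the coupling and on the arithmetic of the edge lengths \cite{ET15}. With it, the gaps are dense for all values of these parameters.

Sec.~\ref{s: bands} uses only the properties of $S$ listed in Lemma~\ref{l: S}. It therefore applies also to $S(z)=\e^{\i z}S_0$ with a constant unitary matrix $S_0$. Under C1 or C2, the spectrum of the magnetic quantum walk $S_0Z_\omega$ with irrational $\omega$ is thus either the whole circle or nowhere dense.

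Several questions are not answered here. For a four-port cell satisfying neither C1 nor C2, the polynomial $R$ can have two zeros. They need not be single-valued functions of the energy, and the last step of our proof does not apply. For cells joined by more than one edge in each direction, two solutions no longer suffice in Lemma~\ref{l: mult}, and a new idea seems to be needed. Finally, our argument is indirect and gives no bound on the size of any gap. It would be interesting to know how the widths of the gaps at high energies depend on the flux and on the ratios of $a$, $b$ and $c$.

\end{document}
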